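\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[a4paper,margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbf P}
\newcommand{\EE}{\mathbf E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\newcommand{\fpm}{\textup{\texttt{(fpm)}}}
\newcommand{\fpmp}{\textup{\texttt{(fpm+)}}}
\newcommand{\CP}{\textup{\texttt{(CP)}}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\Leb}{Leb}

\begin{document}

\title[Physical measures under finite noise]{Finitude of physical measures for typical smooth maps under finite noise}
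\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{Primary 37C40, 37H05; Secondary 37C20, 60J05}
\keywords{Palis conjecture, Markovian random maps, physical measures, critical points, prevalence, coupling}

\begin{abstract}
We study random compositions of finitely many smooth maps of a compact manifold, driven by a Markov chain of positive entropy. The dimension is arbitrary, the maps may have critical points, and nothing is assumed about Lyapunov exponents.

Almost every smooth map of a torus or of a trapping region has the following property. For \emph{every} sufficiently small, finitely supported, non-constant i.i.d.\ additive noise, there are finitely many ergodic stationary measures, all of them are physical, and the random orbit of \emph{every} point almost surely equidistributes to one of them. The same conclusion holds in almost every finite-parameter family of tuples of maps, for every Markov chain of positive entropy and at every parameter without a finite orbit. In particular, Palis' conjecture on the finitude of physical measures holds for smooth random maps with finite noise. The proof shows that a fixed small perturbation of the maps, when it is sampled by a discrete noise, acts as an absolutely continuous noise at all small scales.
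\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a compact smooth manifold of dimension $d\ge1$, possibly with boundary. We regard $X$ as a subset of some $\R^q$ and write $m$ for its normalized volume. Let $T$ be a finite set with $k\ge2$ elements and put $\Omega=T^{\mathbb N}$. A \emph{random map} is a tuple $f=(f_t)_{t\in T}$ of continuous maps of $X$. Its iterates $f^n_\omega=f_{\omega_{n-1}}\circ\dots\circ f_{\omega_0}$ are the fiber maps of the skew-product
\[
F:\Omega\times X\to\Omega\times X,\qquad F(\omega,x)=(\sigma\omega,f_{\omega_0}(x)).
\]

Palis~\cite{Pal00} conjectured that a dense set of smooth systems have finitely many physical measures whose basins cover almost every point. For random maps, two general mechanisms are known to give this conclusion: absolutely continuous noise and contraction. Barrientos, Malicet, Nakamura, Nakano and Toyokawa~\cite{BMNNT25} extended both from independent to Markov noise. The first mechanism is never available when $T$ is finite, and the second excludes chaotic fiber dynamics. We show that typical smooth maps need neither.

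\subsection{Markov measures and finite orbits}
Let $Q$ be an irreducible stochastic matrix on $T$, with stationary vector $p$ and Markov measure $\mathbb P$ on $\Omega$. We write $\mathbb P_t$ for the law of the chain with initial distribution $Q(t,\cdot)$, so that $\mathbb P=\sum_t p(t)\mathbb P_t$. The noise is \emph{branching} if some row of $Q$ has two positive entries. This is equivalent to $\mathbb P$ having positive entropy; otherwise the maps are composed periodically. The noise is \emph{full} if all entries of $Q$ are positive, as for a Bernoulli measure with positive weights.

The pairs $(\omega_{n-1},f^n_\omega(x))$ form a Markov chain on $\hat X=T\times X$, with operator
\[
P\varphi(t,x)=\sum_{t'\in T}Q(t,t')\,\varphi(t',f_{t'}(x)).
\]
A set $K\subset\hat X$ is \emph{invariant} if $(t',f_{t'}(x))\in K$ whenever $(t,x)\in K$ and $Q(t,t')>0$. A \emph{finite orbit} is a non-empty finite invariant set.

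\subsection{Finitude of physical measures}
The \emph{basin} $B(\bar\mu)$ of an $F$-invariant probability $\bar\mu$ is the set of points whose empirical measures under $F$ converge weakly to $\bar\mu$. The measure is \emph{physical} if $(\mathbb P\times m)(B(\bar\mu))>0$. It is \emph{$\mathbb P$-Markovian} if it projects to $\mathbb P$ and its fiber measures depend only on $\omega_0$. In~\cite{BMNNT25}, $F$ is said to satisfy \fpm\ if the basins of finitely many ergodic $\mathbb P$-Markovian physical measures cover $(\mathbb P\times m)$-almost every point. We obtain a stronger property.

\begin{defi}\label{def:fpm}
A random map satisfies \fpmp\ for the noise $\mathbb P$ if the following hold.
\begin{enumerate}[label=\arabic*),leftmargin=0.8cm]
\item $P$ has finitely many ergodic stationary measures $\hat\mu_1,\dots,\hat\mu_r$. Their supports are pairwise disjoint and are the minimal closed invariant sets.
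\item The measures $\bar\mu_i=\int\mathbb P_t\times\delta_x\,d\hat\mu_i(t,x)$ are $F$-invariant, ergodic and $\mathbb P$-Markovian. The functions
\[
v_i(x)=\mathbb P\{\omega:(\omega,x)\in B(\bar\mu_i)\}
\]
are continuous and not identically zero, and $v_1(x)+\dots+v_r(x)=1$ for every $x\in X$.
\item There is $M\ge1$ such that $P^{Mn}\varphi$ converges uniformly as $n\to\infty$, for every $\varphi\in C(\hat X)$.
\end{enumerate}
\end{defi}

\begin{rem}[Physicality and stability]
By 2), every $\bar\mu_i$ is physical and \fpm\ holds. If $P_j$ are Markov operators with $P_j\varphi\to P\varphi$ uniformly for each $\varphi\in C(\hat X)$, then by 1) every limit of $P_j$-stationary measures is a convex combination of the $\hat\mu_i$. So the physical measures are also stochastically stable in the weak sense.
\end{rem}

\subsection{Typical maps}
We use a notion of ``almost every'' of the kind introduced in~\cite{HSY92,KH07}. In \S\ref{ss:probe} we construct an explicit probability $\lambda$ with compact support in $C^\infty(X,\R^D)$, for every $D$. Let $\pi$ be a tubular retraction onto $\inte X$. A property holds for \emph{almost every} $C^2$ map $X\to\inte X$ if, for every such map $f$ and every small enough $\varepsilon>0$, it holds for $\pi\circ(f+\varepsilon V)$ for $\lambda$-a.e.\ $V$. For tuples $(f_t)$, and for families $(f_t^\theta)$ of tuples, we use in the same way the perturbations $\pi\circ(f^\theta_t+\varepsilon V_t)$, where $V=(V_t)_{t\in T}$ takes values in $\R^{kq}$. Such a property is dense in the $C^j$ topology for every $2\le j\le\infty$.

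\subsection{One map and all finite noises}
In our first result only the deterministic map is typical. The noise is chosen afterwards, and no exceptional set of values or weights is removed other than by the condition on finite orbits.

\begin{mainthm}\label{thmA}
Let $X$ be the torus $\mathbb T^d$ or a compact domain of $\R^d$ with smooth boundary. Almost every $C^2$ map $f:X\to\inte X$ has the following properties. Let $T$ be any finite set of at least two translations, shorter than $\frac12\dist(f(X),\partial X)$ if $X$ is a domain, and put $f_t=f+t$.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=0.9cm]
\item For every branching noise on $T$, the random map has a finite orbit or satisfies \fpmp.
\item There is $\tau_0>0$, depending only on $f$, such that \fpmp\ holds for every full noise on $T$ whenever $|t|<\tau_0$ for all $t\in T$.
\end{enumerate}
\end{mainthm}

For example, arbitrarily $C^\infty$-close to any smooth multimodal or H\'enon map on a trapping region there is a map $f$ such that the coin-tossing system $x\mapsto f(x)\pm t$ satisfies \fpmp\ for all small $t\neq0$ and all biases of the coin. Ara\'ujo~\cite{Ara00} proved finitude for absolutely continuous noise, and his theorem was generalized in~\cite{BNNT22,BMNNT25}. Theorem~\ref{thmA} says that for a typical map two atoms suffice.

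\subsection{Tuples and families of tuples}

\begin{mainthm}\label{thmB}
Let $\Theta\subset\R^\kappa$ be a compact cube, $\kappa\ge0$. For almost every $C^2$ family $(f^\theta_t)_{t\in T}$, $\theta\in\Theta$, of maps $X\to\inte X$, the following hold.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=0.9cm]
\item For every $\theta\in\Theta$ and every branching noise, $f^\theta$ has a finite orbit or satisfies \fpmp.
\item The set of $\theta$ with a finite orbit for some branching noise has Hausdorff dimension at most $\kappa-d$. For full noises the bound is $\kappa-(k-1)d$. When the bound is negative, the set is empty.
\end{enumerate}
\end{mainthm}

Thus, for a full noise and $k>1+\kappa/d$, every parameter of almost every family has finitely many physical measures. Compare Berger's locally Baire generic families of deterministic maps with infinitely many sinks at every parameter~\cite{Ber16}. The case $\kappa=0$ is the finite noise version of Palis' conjecture.

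\begin{maincor}\label{corC}
For every $k\ge2$, almost every $k$-tuple of $C^2$ maps $X\to\inte X$ satisfies \fpmp\ for all irreducible Markov measures of positive entropy simultaneously.
\end{maincor}

The earlier results for finite noise that we know rely on contraction or on expansion hypotheses. Kleptsyn and Volk~\cite{KV14} and Malicet~\cite{Mal17} treated injective one-dimensional maps, where contraction is forced. Mostly contracting maps were treated in~\cite{BM24} and~\cite{BMNNT25}, and Corollary~\ref{corC} removes that hypothesis from their finitude theorems for almost every smooth tuple. Brown and Rodriguez Hertz~\cite{BRH17} classified hyperbolic stationary measures of surface diffeomorphisms. Ergodicity and equidistribution under expansion hypotheses, for diffeomorphisms in or near the conservative class, are proved in~\cite{DDZ26,BZ26}. Non-invertible maps behave differently: they can have atomic physical measures although there is no common invariant measure~\cite{GK26}. The closest deterministic result is Tsujii's theorem~\cite{Tsu05} on generic partially hyperbolic surface endomorphisms, which also allows critical points and zero exponents.

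Our perturbations use infinitely many parameters, so the theorems say nothing about a prescribed polynomial family. We also do not claim openness or a rate of convergence.

\subsection{The method}
The function $V$ is a sum of bumps with independent coefficients, at all scales. It is fixed once and for all, so it is not a noise. However, after a short time the random orbit of a point $x$ is spread over many bumps of a given small scale, and it rarely comes back to the one it visits. By an entropy bound, the distant future hardly depends on which bump was visited. Replacing $x$ by a very close point $y$ amounts to shifting the coefficients of these bumps slightly. By Hoeffding's inequality such a shift has almost no effect, outside a set of $V$ so small that we can sum over all points, parameters and matrices $Q$. Hence the orbits of $x$ and $y$ can be coupled so as to end much closer than they started. We then repeat the argument at the next scale.

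Several ingredients have precedents. Counting discretized pseudo-orbits under a random perturbation comes from Kaloshin and Hunt~\cite{KH07}. The entropy bound is the one used by Benjamini, Duminil-Copin, Kozma and Yadin~\cite{BDKY15}. That a frozen environment acts as fresh noise on paths which seldom meet is a familiar idea for random walks in random environments~\cite{BS02}. Tang and Li~\cite{TL26} use it, with multi-scale perturbations, for conservative $C^1$ diffeomorphisms. The coupling property that we obtain is a uniform version of the asymptotic strong Feller property of Hairer and Mattingly~\cite{HM06}.

\subsection{Organization of the paper}
Section~\ref{s:unfold} defines $\lambda$ and states a general coupling theorem, Theorem~\ref{thm:CP}. Section~\ref{s:coinc} shows that typical maps have few coincidences, and Section~\ref{s:spread} deduces that random orbits spread out. Theorem~\ref{thm:CP} is proved in Section~\ref{s:coupling}. In Section~\ref{s:ergodic} we pass from coupling to \fpmp, and in Section~\ref{s:final} we prove Theorems~\ref{thmA} and~\ref{thmB}.

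\section{Random unfoldings}\label{s:unfold}

\subsection{The measure $\lambda$}\label{ss:probe}
For each integer $\rho\ge1$ put $\eta=e^{-\rho}$ and choose a maximal $\eta/10$-separated set $\cN_\rho\subset X$. We treat the sets $\cN_\rho$ as disjoint index sets. Let $c_\rho(x)$ be the point of $\cN_\rho$ nearest to $x$, with a fixed rule for ties, so that $|x-c_\rho(x)|\le\eta/10$. For $c\in\cN_\rho$ let $B_c\subset\R^q$ be the open ball of center $c$ and radius $\eta/4$. We have $\#\cN_\rho=O(\eta^{-d})$, and each point is within $\eta$ of boundedly many elements of $\cN_\rho$.

Fix a smooth $\chi:\R^q\to[0,1]$ equal to $1$ on $\{|x|\le1/5\}$ and supported in $\{|x|<1/4\}$. Define
\[
V(x)=\sum_{\rho\ge1}a_\rho\sum_{c\in\cN_\rho}\chi\big(e^{\rho}(x-c)\big)\,\big(\zeta_c+Z_c(x-c)\big),\qquad a_\rho=a\rho^{-\rho}.
\]
Here $\zeta_c\in\R^D$ and $Z_c\in\R^{D\times q}$, and all their entries are independent and uniform in $[-1,1]$. The $\rho$-th term has $C^j$ norm $O_j(\rho^{-\rho}e^{j\rho})$, so the series converges in $C^\infty$ uniformly in the coefficients. We fix $a>0$ so that the entries of $V$, $DV$ and $D^2V$ are always bounded by $1$. Let $\lambda$ be the law of $V$.

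Write $jV(x)=(V(x),DV(x))\in[-1,1]^b$, where $b=D(q+1)$.

\begin{lem}\label{lem:jets}
If $x_1,\dots,x_N\in X$ are at mutual distances at least $e^{-\rho}/2$, then the law of $(jV(x_i))_{i\le N}$ has density at most $a_\rho^{-bN}$.
\end{lem}

\begin{proof}
Put $c_i=c_\rho(x_i)$. Then $x_j\notin B_{c_i}$ for $j\ne i$. Given the coefficients at all other centers, $jV(x_i)$ is a constant plus $a_\rho(\zeta_{c_i}+Z_{c_i}(x_i-c_i),Z_{c_i})$. These vectors are independent, and each has density at most $a_\rho^{-b}$.
\end{proof}

\subsection{The coupling theorem}

\begin{defi}
An \emph{unfolding} consists of a compact cube $\Theta\subset\R^\kappa$, an open set $U\subset\R^D$, $C^2$ maps $G:\Theta\times X\to U$ and $h_t:\Theta\times U\to\inte X$ for $t\in T$, and a number $\varepsilon>0$ with $G(\Theta\times X)+[-2\varepsilon,2\varepsilon]^D\subset U$, such that for every $\theta$:
\begin{enumerate}[label=\arabic*),leftmargin=0.8cm]
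\item each $h_t(\theta,\cdot)$ is a submersion;
\item for $t\neq t'$, the map $(h_t(\theta,\cdot),h_{t'}(\theta,\cdot))$ is transverse to the diagonal of $X\times X$.
\end{enumerate}
We put $H_t(\theta,x,u)=h_t(\theta,G(\theta,x)+\varepsilon u)$ and $f^{\theta,V}_t(x)=H_t(\theta,x,V(x))$.
\end{defi}

We usually write $f_t$ for $f_t^{\theta,V}$. The chain started at $\hat x$ is $\hat x_n=(t_n,x_n)$. Its law is $\PP_{\hat x}$, and the law of $\hat x_n$ is $P^n_{\hat x}$. The distance between $(t,x)$ and $(t',y)$ is $|x-y|$ if $t=t'$, and $1+\operatorname{diam}X$ otherwise.

\begin{defi}
The chain has the \emph{coupling property} \CP\ if for every $\beta>0$ there are $\alpha_0>0$ and $N_0$ with the following property. If $\dist(\hat x,\hat y)\le\alpha_0$ and $N\ge N_0$, then $P^N_{\hat x}$ and $P^N_{\hat y}$ have a coupling under which the distance is at most $e^{-\sqrt N}$ with probability at least $1-\beta$.
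\end{defi}

\begin{thm}\label{thm:CP}
Fix an unfolding. For $\lambda$-a.e.\ $V$, every $\theta\in\Theta$ and every branching noise, $f^{\theta,V}$ has a finite orbit or satisfies \CP.
\end{thm}

The unfolding is fixed until the end of Section~\ref{s:coupling}. The letter $C$ denotes constants that depend only on it.

\subsection{Volume estimates}
Let $J_t(\theta,x,u,Z)$ be the absolute value of the determinant of $\partial_xH_t+\partial_uH_t\circ Z$ on $T_xX$. Thus $|\det Df_t(x)|=J_t(\theta,x,jV(x))$. Put $J(x)=\min_t|\det Df_t(x)|$. The functions $H_t$, $J_t$, $f_t$ and $J$ are $C$-Lipschitz in all their arguments, including $\theta$, when the entries of $u$ and $Z$ are bounded by $2$.

\begin{lem}\label{lem:vol}
The following hold uniformly in $\theta$, $x$, $V$, $t\ne t'$ and $0<\delta<1$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=0.9cm]
\item The image of Lebesgue measure on $[-2,2]^D$ under $H_t(\theta,x,\cdot)$ is at most $Cm$.
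\item $\Leb\{u\in[-2,2]^D:|H_t(\theta,x,u)-H_{t'}(\theta,x,u)|\le\delta\}\le C\delta^d$.
\item $\Leb\{Z\in[-2,2]^{D\times q}:J_t(\theta,x,u,Z)\le\delta\}\le C\delta^{1/d}$ for every $u\in[-2,2]^D$.
\item $m\{y:J(y)>\delta,\ f_t(y)\in A\}\le C\delta^{-d-1}m(A)$ for every Borel set $A$.
\end{enumerate}
\end{lem}

\begin{proof}
Items (i) and (ii) follow from the local form of submersions and compactness. In (iii) the determinant is a polynomial in $Z$ of degree $d$. It is non-zero because $\partial_uH_t$ is onto, so by compactness its maximum modulus on the cube is bounded below. Now use the Remez inequality~\cite{BG73}: on a cube, a polynomial $g$ of degree $d$ satisfies $\Leb\{|g|\le\delta\max|g|\}\le C\delta^{1/d}$. For (iv), $f_t$ is injective on the ball of radius $\delta/C$ around any point where $J>\delta$. Cover $\{J>\delta\}$ by $C\delta^{-d}$ such balls and change variables in each.
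\end{proof}

\section{Few coincidences}\label{s:coinc}

The two lemmas of this section do not involve the noise. In both, $\eta=e^{-\rho}$. Put $E=d(d+\kappa+1)$.

\begin{lem}\label{lem:config}
For $\lambda$-a.e.\ $V$, all large $\rho$ and all $\theta$, the following holds with $\delta=\exp(-\rho\log^3\rho)$. Let $x_1,\dots,x_N$, with $N\le\log\rho$, be at mutual distances greater than $\eta$. Assume that for each $i\geq2$ there are $j<i$ and $t$ with $|x_i-f_t(x_j)|\le\delta$. Call $i$ \emph{special} if $J(x_i)\le\delta$, or if
\[
|f_t(x_i)-f_{t'}(x_j)|\le\delta\quad\text{for some $j\le i$ and $t,t'\in T$ with $(j,t')\ne(i,t)$.}
\]
Then fewer than $E$ indices are special. Consequently,
\begin{equation}\label{eq:edges}
\#\big\{(i,t):\dist(f_t(x_i),\{x_1,\dots,x_N\})\le\delta/2\big\}\le N+kE.
\end{equation}
\end{lem}

\begin{proof}
Suppose that $E$ indices are special, and mark them. Replace $\theta$ and $x_1$ by the nearest points $\theta'$ and $x'_1$ of fixed $\delta$-nets. Replace $jV(x_i)$ by the nearest point $\xi_i=(u_i,Z_i)$ of $\delta\mathbb Z^b\cap[-1,1]^b$. Define inductively $y_{i,t}=H_t(\theta',x'_i,u_i)$ and $x'_i=y_{j,t}$, where $(j,t)$ is the pair attached to $i$ by the hypothesis. Errors grow by a factor at most $C$ at each step, and $C^N$ is at most a fixed power of $\rho$. So, with $\delta_1=\rho^C\delta$:
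\begin{enumerate}[label=(\alph*),leftmargin=0.9cm]
\item the points $x'_i$ are at mutual distances at least $\eta/2$;
\item for each marked $i$, either $J_t(\theta',x'_i,\xi_i)\le\delta_1$ for some $t$, or $|y_{i,t}-y_{j,t'}|\le\delta_1$ for some $(j,t')\ne(i,t)$ with $j\le i$;
\item $|jV(x'_i)-\xi_i|\le\delta_1$ for all $i$.
\end{enumerate}

Conditions (a) and (b) do not involve $V$. We count the data that satisfy them. For a given $N$ there are at most $(2kN)^N$ choices of pairs and marks, and $C\delta^{-d-\kappa}$ choices of $(\theta',x'_1)$. Choose $\xi_1,\xi_2,\dots$ in turn. When $\xi_i$ is chosen, $x_i'$ and all $y_{j,t'}$ with $j<i$ are already known. There are at most $C\delta^{-b}$ choices for $\xi_i$. If $i$ is marked, Lemma~\ref{lem:vol}(i)--(iii) leaves at most $\rho^C\delta^{-b+1/d}$ choices.

For fixed data, (c) has probability at most $(C\delta_1/a_\rho)^{bN}$ by Lemma~\ref{lem:jets}. Summing over the data and over $N\le\log\rho$, the probability of failure at level $\rho$ is at most
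\[
\delta^{E/d-d-\kappa}\exp(C\rho\log^2\rho)\le\delta^{1/2}
\]
for large $\rho$. The Borel--Cantelli lemma gives the first claim.

For~\eqref{eq:edges}, order the pairs $(i,t)$ lexicographically. If a pair is not the first one that lands within $\delta/2$ of a given point, then $i$ is special.
\end{proof}

From now on $s=s(\rho)=\lceil\log^2\rho\rceil$. The \emph{path} of a word $t_1\dots t_n$ from $x$ is given by $x_0=x$ and $x_j=f_{t_j}(x_{j-1})$.

\begin{lem}\label{lem:merge}
Let $R=\kappa+3$. For $\lambda$-a.e.\ $V$ and all large $\rho$, there do not exist $\theta\in\Theta$, points $x,z\in X$, paths $(x^i_j)_{0\le j\le s}$ from $x$ and times $j_i<s$, for $i=1,\dots,R$, such that for every $i$:
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=0.9cm]
\item $|x^i_s-z|\le e^{-\rho^2}$;
\item $J(x^i_j)>\eta$ for $j_i<j<s$;
\item $|x^i_{j_i}-x^{i'}_j|>\eta$ whenever $i'\le i$ and $(i',j)\ne(i,j_i)$.
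\end{enumerate}
\end{lem}

\begin{proof}
Put $\delta=e^{-\rho^2}$, and note that $\exp(C\rho s)=\delta^{-o(1)}$. Suppose that such objects exist. Keep the words, and move $(\theta,x,z)$ to a fixed net of mesh $C^{-s}\delta$. Then (a)--(c) still hold with $2\delta$ and $\eta/2$. Put $c_i=c_\rho(x^i_{j_i})$. These centers are distinct, and for each $i$ the following event $\mathcal E_i$ occurs:
\begin{quote}
the $i$-th path has $c_\rho(x^i_{j_i})=c_i$, meets $B_{c_i}$ only at time $j_i$, avoids $B_{c_{i'}}$ for all $i'>i$, has $J(x^i_j)>\eta/2$ for $j_i<j<s$, and ends within $2\delta$ of $z$.
\end{quote}
There are $\delta^{-2d-\kappa-o(1)}$ choices of net points, words, times and distinct centers. Fix one.

Condition on all coefficients except $\zeta_{c_i}$, and let $V^0$ be obtained by setting $\zeta_{c_i}=0$. On $\mathcal E_i$, every step of the $i$-th path other than the one leaving time $j_i$ is a step of $f^{\theta,V^0}$, with the same Jacobian. Let $y$ be the point of the $V^0$-path at time $j_i$. The next point is $H_t(\theta,y,V^0(y)+a_\rho\zeta_{c_i})$, where $t$ is the next letter. By Lemma~\ref{lem:vol}(i), its law is at most $Ca_\rho^{-D}m$. Applying Lemma~\ref{lem:vol}(iv) to the remaining steps, we bound the conditional probability of $\mathcal E_i$ by
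\[
Ca_\rho^{-D}\,(C\eta^{-d-1})^{s}\,\delta^d=\delta^{d-o(1)}.
\]

The event $\mathcal E_i$ does not depend on $\zeta_{c_{i'}}$ for $i'>i$. Integrating in $\zeta_{c_R},\dots,\zeta_{c_1}$ in this order shows that all the events occur with probability at most $\delta^{Rd-o(1)}$. Since $Rd\ge2d+\kappa+1$, the Borel--Cantelli lemma finishes the proof.
\end{proof}

\section{Spreading of random orbits}\label{s:spread}

In this section $V$ satisfies the conclusions of Lemmas~\ref{lem:config} and~\ref{lem:merge}. We fix $\theta$ and a branching noise for which there is no finite orbit. The meaning of ``large $\rho$'' may depend on these data, but not on points of $\hat X$. Put
\[
\eta=e^{-\rho},\qquad \ell=\lceil\log^{1/3}\rho\rceil,\qquad\beta(\rho)=\exp(-\log^{1/4}\rho).
\]

\subsection{Thin graphs}
We consider finite rooted directed graphs whose edges are labelled by $T$, with at most one edge of each label leaving each vertex. A word is \emph{readable} from a vertex if it labels a directed path starting there. A non-empty set of pairs $(t,v)$, with $t\in T$ and $v$ a vertex, is \emph{closed} if it has the following property: for each of its pairs $(t,v)$ and each $t'$ with $Q(t,t')>0$, an edge labelled $t'$ leads from $v$ to some $v'$, and $(t',v')$ is in the set.

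Put $E_1=(k+1)E$ and $E_2=(E_1+1)k^{k+1}$. A graph is \emph{thin} if:
\begin{enumerate}[label=(T\arabic*),leftmargin=1.2cm]
\item every vertex is reached from the root in at most $\ell$ steps;
\item $\sum_v(\operatorname{outdeg}v-1)^+\le E_1$;
\item there is no closed set with at most $E_2$ elements.
\end{enumerate}

\begin{lem}\label{lem:thin}
There are $C_0,c_0>0$ such that, for large $\ell$, there are at most $e^{C_0\ell}$ thin graphs up to isomorphism. For each of them and each initial state $t_0$, the random word $t_1\dots t_\ell$ is readable from the root with probability at most $e^{-2c_0\ell}$.
\end{lem}

\begin{proof}
A breadth-first spanning tree has depth at most $\ell$ and at most $E_1+1$ leaves. So it is described by at most $E_1+1$ words of length at most $\ell$, and it has $O(\ell)$ vertices. By (T2) there are at most $E_1+1$ further edges. This gives the count.

We claim that for every pair $(t,v)$, some word of length at most $E_2$ has positive probability from the state $t$ and is not readable from $v$. Suppose not. For $j\le E_2$, let $S_j$ be the set of pairs reached from $(t,v)$ by words of positive probability and length at most $j$. Among any $k$ consecutive states of the noise, one has two possible successors, because $Q$ is irreducible and not a cyclic permutation. If this happens before time $E_2$, the current vertex has out-degree at least two. There are at most $E_1$ such vertices. Hence each element of $S_j$ other than $(t,v)$ is obtained by reading a non-empty word of length at most $k$ from $v$ or from one of these vertices. It follows that $\#S_j\le E_2$. So $S_j=S_{j+1}$ for some $j<E_2$, and $S_j$ is closed. This contradicts (T3).

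Let $q_0<1$ be the least positive entry of $Q$. By the claim and the Markov property, the random word is readable with probability at most $(1-q_0^{E_2})^{\lfloor\ell/E_2\rfloor}$.
\end{proof}

\begin{prop}\label{prop:weak}
For large $\rho$, all $\hat x\in\hat X$ and all $z\in X$,
\[
\PP_{\hat x}\Big(J(x_\ell)\le\eta\ \text{ or }\ \dist\big(x_\ell,\{z,x_0,\dots,x_{\ell-1}\}\big)\le\eta\Big)\le e^{-c_0\ell}.
\]
\end{prop}

\begin{proof}
Let $W$ be the set of words of length $\ell$ in this event, and suppose that its probability exceeds $e^{-c_0\ell}$. Fix an integer $R_0>C_0/c_0$ and sample $R_0$ independent words conditioned to lie in $W$. By Lemma~\ref{lem:thin}, the probability that some thin graph reads all of them from its root is at most $e^{C_0\ell-R_0c_0\ell}<1$. So we can fix $R_0$ words of $W$ that no thin graph reads simultaneously. We obtain a contradiction by constructing such a graph.

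The paths of these words from $x$ contain at most $R_0(\ell+1)$ points, with $O(\ell^2)$ mutual distances. Iterate the map $\rho'\mapsto\lceil\rho'\log^4\rho'\rceil$ from $\lceil\sqrt\rho\,\rceil$. Since $\ell^2\log\log\rho=o(\log\rho)$, there are more iterates below $\rho$ than any fixed multiple of $\ell^2$. So there are consecutive iterates $\rho'<\rho''\le\rho$ such that no mutual distance lies in $(e^{-\rho''},e^{-\rho'}]$.

Being within $e^{-\rho'}$ is therefore an equivalence relation on these points, and its classes have diameter at most $e^{-\rho''}$. Take the classes as vertices and the class of $x$ as root. For each step $y\mapsto f_t(y)$ of one of the paths, join the class of $y$ to the class of $f_t(y)$ by an edge labelled $t$. Since $Ce^{-\rho''}\le e^{-\rho'}$, the endpoint depends only on $t$ and on the class of $y$, and we keep one copy of each edge. This graph reads our words and satisfies (T1).

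Choose one point in each of the $N$ classes and list them in breadth-first order. Lemma~\ref{lem:config} applies at level $\rho'$, because $N\le\log\rho'$ and $Ce^{-\rho''}$ is much smaller than $\exp(-\rho'\log^3\rho')$. By~\eqref{eq:edges} the graph has at most $N+kE$ edges.

Consider a vertex with no outgoing edge. It contains only endpoints of paths, so these endpoints are not within $\eta$ of earlier points of their paths. By the definition of $W$, the vertex contains a point with $J\le\eta$ or a point within $\eta$ of $z$. In the first case it is special, and the second case occurs for at most one vertex. So at most $E$ vertices have no outgoing edge, and
\[
\textstyle\sum_v(\operatorname{outdeg}v-1)^+\le(N+kE)-(N-E)=E_1.
\]

Finally, a closed set with at most $E_2$ elements gives a subset of $\hat X$ of the same size that is invariant up to an error $Ce^{-\sqrt\rho}$. If such sets existed for arbitrarily large $\rho$, a limit of them would be a finite orbit. So (T3) holds for large $\rho$, and the graph is thin.
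\end{proof}

\subsection{Regular paths}
The bound in Proposition~\ref{prop:weak} is larger than every negative power of $\rho$, which is too weak for our purpose. We improve it by discarding a small set of paths. A path $x_0,\dots,x_s$ is \emph{regular} if
\[
J(x_j)>\eta\quad\text{and}\quad|x_j-x_i|>\eta\qquad\text{for all $\ell\le j\le s$ and $0\le i<j$.}
\]

\begin{prop}\label{prop:strong}
For large $\rho$, all $\hat x\in\hat X$ and all $z\in X$,
\begin{gather*}
\PP_{\hat x}(x_0,\dots,x_s\text{ is not regular})\le\beta(\rho),\\
\PP_{\hat x}\big(x_0,\dots,x_s\text{ is regular and }|x_s-z|\le e^{-\rho^2}\big)\le\rho^{-50}.
\end{gather*}
\end{prop}

\begin{proof}
For each $j\ge\ell$, condition on the past up to time $j-\ell$ and apply Proposition~\ref{prop:weak} with $z=x_i$ for each $i\le j-\ell$. This bounds the first probability by $(s+1)^2e^{-c_0\ell}\le\beta(\rho)$.

Suppose that the second event has probability greater than $\rho^{-50}$. We choose in it, one at a time, $R$ paths as in Lemma~\ref{lem:merge}. Let $Y$ be the set of points of the paths already chosen, so that $\#Y\le R(s+1)$. Put $\nu=\lfloor(s-1)/\ell\rfloor$. By Proposition~\ref{prop:weak} and the Markov property, the probability that $x_\ell,x_{2\ell},\dots,x_{\nu\ell}$ all lie within $\eta$ of $Y$ is at most
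\[
\big(R(s+1)e^{-c_0\ell}\big)^\nu\le2^{-\nu}<\rho^{-50}.
\]
So some path in the event has a time $j\in[\ell,s)$ at which it is farther than $\eta$ from $Y$. We take this path and this time. Conditions (a)--(c) of Lemma~\ref{lem:merge} follow from this choice and regularity. After $R$ steps we contradict that lemma.
\end{proof}

\section{Coupling: Proof of Theorem~\ref{thm:CP}}\label{s:coupling}

Put $\alpha(\rho)=e^{-\rho^4}$ and $d_\rho=\min\{1,\dist/\alpha(2\rho)\}$. For a signed measure $\mu$ on $\hat X$, let $\|\mu\|_\rho$ be the supremum of $|\int\varphi\,d\mu|$ over the functions $\varphi:\hat X\to[0,1]$ that are $1$-Lipschitz for $d_\rho$. The difference of two sub-probability measures has norm at most $1$. By Kantorovich duality, two probabilities $\mu,\mu'$ have a coupling under which
\begin{equation}\label{eq:kant}
\text{the distance exceeds $\alpha(2\rho)$ with probability at most $\|\mu-\mu'\|_\rho$.}
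\end{equation}
We want to pass from distance $\alpha(\rho)$ to distance $\alpha(2\rho)$. So we need to bound
\[
D_\rho(\hat x,n)=\sup\big\{\|P^n_{\hat x}-P^n_{\hat y}\|_\rho:\dist(\hat x,\hat y)\le\alpha(\rho)\big\}.
\]

\subsection{One change of scale}

\begin{prop}\label{prop:key}
For $\lambda$-a.e.\ $V$ and all large $\rho$, the following holds for every $\theta$, every stochastic matrix $Q$, every $\hat x$, every integer $n$ with $s<n\le\rho^7$, and every $\beta\ge1/\rho$. Assume that
\begin{enumerate}[label=\textup{(G\arabic*)},leftmargin=1.2cm]
\item $\PP_{\hat x}\big(\dist(x_s,Y)\le e^{-\rho^2}\big)\le\beta$ for every $Y\subset X$ with $\#Y\le\rho^{40}$;
\item $\PP_{\hat x}\big(|x_j-x_s|\le\frac12e^{-\rho^2}\text{ for some }0\le j\le n,\ j\ne s\big)\le\beta$;
\item $\EE_{\hat x}\|P^{n-s}_{\hat x_s}-P^n_{\hat x}\|_\rho\le\beta$.
\end{enumerate}
Then $D_\rho(\hat x,n)\le C\beta$.
\end{prop}

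\begin{proof}
We use the bumps of level $\rho^3$. In this proof $\eta=e^{-\rho^3}$, $\cN=\cN_{\rho^3}$ and $\|\cdot\|=\|\cdot\|_\rho$. For $c\in\cN$, let $B'_c\supset B_c$ be the open ball of center $c$ and radius $\eta/2$.

\smallskip
\emph{Step 1: discretization.} Let $\hat x=(t,x)$ and $\hat y=(t,y)$ be within $\alpha(\rho)$. Move $\theta,Q,x,y$ to fixed nets of mesh $e^{-\rho^8}$. Every path of length at most $\rho^7$ moves by at most $e^{-\rho^7}$. The law of the word of that length changes by at most $e^{-\rho^7}$ in total variation. The norms in the statement therefore change by $o(1/\rho)$.

So it suffices to bound $\|P^n_{\hat x}-P^n_{\hat y}\|$ for data $(\theta,Q,t,x,y,n)$ taken from the nets, with $|x-y|\le2\alpha(\rho)$. We may assume (G1)--(G3) with $2\beta$ in place of $\beta$ and with $\eta$ in place of both radii. There are at most $\exp(C\rho^8)$ such data.

\smallskip
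\emph{Step 2: a sum of independent variables.} Fix the data, without assuming (G1)--(G3). For a word $w$ of length $s$, let $\PP(w)$ be its probability from the state $t$. Let $(x_j)$ and $(y_j)$ be its paths from $x$ and $y$, and put $c(w)=c_{\rho^3}(x_s)$. We have $|x_j-y_j|\le e^{-\rho^4/2}$ for $j\le s$.

Fix a subset $\cC\subset\cN$, and let $V^0$ be obtained by setting $\zeta_c=0$ for all $c\in\cC$. Let $K^j_{\hat z}$ be the law at time $j$ of the chain from $\hat z$, restricted to the paths that avoid $\bigcup_{c\in\cC}B_c$ at times $0,\dots,j-1$. This sub-probability measure depends only on $V^0$. Put
\[
\mu_\cC=K^n_{\hat x},\qquad \Phi_{t'}(u)=\sum_{t''}Q(t',t'')K^{n-s-1}_{(t'',h_{t''}(\theta,u))},\qquad\Psi(t',z)=\Phi_{t'}\big(G(\theta,z)+\varepsilon V(z)\big).
\]
Thus $\Psi(\hat z)$ is $P^{n-s}_{\hat z}$ restricted to the paths that avoid these balls at times $1,\dots,n-s-1$.

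Call $w$ \emph{marked} if $c(w)\in\cC$, and $(s,c(w))$ is the only pair $(j,c)$ with $j\le s$, $c\in\cC$ and $x_j\in B'_c$. Let $\pi_c$ be the total probability of the marked words with $c(w)=c$. Let $W_\cC$ be the set of marked words with $\pi_{c(w)}\le\rho^{-30}$, and define
\[
S_\cC=\sum_{w\in W_\cC}\PP(w)\Big(\|\Psi(\hat y_s)-\mu_\cC\|-\|\Psi(\hat x_s)-\mu_\cC\|\Big).
\]

Both paths of a marked word avoid the balls $B_c$, $c\in\cC$, before time $s$. So $W_\cC$ and the paths of its words depend only on $V^0$. At $x_s$ and $y_s$, the cutoff function at $c(w)$ equals $1$, and those at the other centers of $\cC$ vanish. Hence, with $a'=\varepsilon a_{\rho^3}$,
\[
\Psi(\hat x_s)=\Phi_{t_s}(u_w+a'\zeta_{c(w)}),\qquad\Psi(\hat y_s)=\Phi_{t_s}(u'_w+a'\zeta_{c(w)}).
\]
Here $u_w$ and $u'_w$ depend only on $V^0$, and $|u_w-u'_w|\le Ce^{-\rho^4/2}$.

Condition on all coefficients other than the $\zeta_c$, $c\in\cC$. The two arguments of $\Phi_{t_s}$ are then uniform on cubes, and their laws differ by at most $C|u_w-u'_w|/a'\le e^{-\rho}$ in total variation. So the conditional mean of $S_\cC$ is at most $e^{-\rho}$. Grouping the words by $c(w)$ writes $S_\cC$ as a sum of independent variables. They are bounded in absolute value by numbers $\pi_c\le\rho^{-30}$ whose sum is at most $1$. Hoeffding's lemma gives, for large $\rho$,
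\[
\int\exp(\rho^{21}S_\cC)\,d\lambda\le\exp\big(\rho^{21}e^{-\rho}+\tfrac12\rho^{42}\rho^{-30}\big)\le\exp\big(1+\tfrac12\rho^{12}\big).
\]

Now choose $\cC$ at random, independently of $V$, by including each center independently with probability $\gamma=\rho^{-8}$. Let $S$ be the average of $S_\cC$ over $\cC$. By Jensen's inequality, $S$ satisfies the same exponential bound. Therefore
\[
\lambda(S>\rho^{-9})\le\exp\big(1-\tfrac12\rho^{12}\big).
\]
This is summable over the $\exp(C\rho^8)$ data and over $\rho$. So for $\lambda$-a.e.\ $V$, all large $\rho$ and all data,
\begin{equation}\label{eq:S}
S\le\gamma/\rho.
\end{equation}

\smallskip
\emph{Step 3: a lower bound for $S$.} Fix such a $V$, and data that satisfy the hypotheses of Step~1. Put
\[
\mu=P^n_{\hat x},\qquad\Delta_x(w)=\|P^{n-s}_{\hat x_s}-\mu\|,\qquad\Delta_y(w)=\|P^{n-s}_{\hat y_s}-\mu\|.
\]
Let $L_0$, $L_x(w)$ and $L_y(w)$ be one minus the masses of $\mu_\cC$, $\Psi(\hat x_s)$ and $\Psi(\hat y_s)$. Testing on the constant function gives $L_y(w)\le\|\Psi(\hat y_s)-\mu\|$. Hence $\Delta_y(w)\le2\|\Psi(\hat y_s)-\mu\|$. By the triangle inequality,
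\begin{equation}\label{eq:term}
\|\Psi(\hat y_s)-\mu_\cC\|-\|\Psi(\hat x_s)-\mu_\cC\|\ge\tfrac12\Delta_y(w)-\Delta_x(w)-L_x(w)-2L_0.
\end{equation}

Call $c\in\cN$ \emph{heavy} if the chain from $\hat x$ visits $B'_c$ by time $n$ with probability greater than $\rho^{-30}$. A path meets at most $Cn$ of these balls by time $n$, so at most $Cn\rho^{30}\le\rho^{40}$ centers are heavy. Call $w$ \emph{good} if $c(w)$ is not heavy and $x_j\notin B'_{c(w)}$ for all $j<s$. By (G1) and (G2), the words that are not good have total probability at most $4\beta$.

Every word belongs to $W_\cC$ with probability at most $\gamma$. For a good word, the condition $\pi_{c(w)}\le\rho^{-30}$ always holds. So a good word belongs to $W_\cC$ with probability at least $\gamma(1-Cs\gamma)\ge\gamma/2$.

Let $g(w)$ be the probability, given $w$, that the chain from $\hat x$ visits $B_{c(w)}$ at a time in $(s,n)$. Let $w$ be good, and condition on $c(w)\in\cC$. A given path meets the ball of another center of $\cC$ with probability at most $Cn\gamma\le C/\rho$. So the conditional mean of $L_x(w)$ is at most $g(w)+C/\rho$. As $c(w)$ is not heavy, the conditional mean of $L_0$ is at most $\rho^{-30}+C/\rho$.

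We use~\eqref{eq:term} for good words and the lower bound $-1$ for the others. This gives
\[
S\ge\frac\gamma4\sum_{w\text{ good}}\PP(w)\Delta_y(w)-\gamma\sum_w\PP(w)\big(\Delta_x(w)+g(w)\big)-\frac{C\gamma}{\rho}-4\beta\gamma.
\]
The second sum is at most $4\beta$ by (G2) and (G3). With~\eqref{eq:S} and $\beta\geq1/\rho$, we find that the first sum is at most $C\beta$. Therefore
\[
\|P^n_{\hat y}-\mu\|\le\sum_w\PP(w)\Delta_y(w)\le C\beta.\qedhere
\]
\end{proof}

\subsection{The hypotheses hold at most times}
Fix $V$ satisfying the conclusions of Lemmas~\ref{lem:config} and~\ref{lem:merge} and of Proposition~\ref{prop:key}. Fix $\theta$ and a branching noise with no finite orbit. Let $I_\rho$ be the set of integers in $[\rho^6,2\rho^6)$.

\begin{lem}\label{lem:average}
For large $\rho$, every $\hat x$ and every integer $N\in[3\rho^6,192\rho^6)$,
\[
\rho^{-6}\sum_{\tau\in I_\rho}\EE_{\hat x}D_\rho(\hat x_\tau,N-\tau)\le C\beta(\rho).
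\]
\end{lem}

\begin{proof}
By Proposition~\ref{prop:strong}, (G1) holds at every point with the constant $\beta(\rho)+\rho^{-10}\le2\beta(\rho)$. Let $\Gamma_2$ and $\Gamma_3$ be the left sides of (G2) and (G3) for the point $\hat x_\tau$ and $n=N-\tau$. Proposition~\ref{prop:key} gives
\[
D_\rho(\hat x_\tau,N-\tau)\le C\big(2\beta(\rho)+\Gamma_2+\Gamma_3\big).
\]
It remains to bound the averages of $\Gamma_2$ and $\Gamma_3$.

Put $\delta=e^{-\rho^2}$. Call a time $i\in[s,N]$ \emph{fresh} if $|x_i-x_j|>\delta$ for all $j<i$. Apply Proposition~\ref{prop:strong} from time $i-s$, with $z=x_j$ for each $j<i-s$. Regularity takes care of the remaining $j$. So $i$ fails to be fresh with probability at most $\beta(\rho)+N\rho^{-50}\le2\beta(\rho)$.

Call $i\in[s,N]$ \emph{repeated} if $|x_j-x_i|\le\delta/2$ for some $j\le N$ with $j\neq i$. If $i$ is fresh and repeated, then $j>i$ and $j$ is not fresh. Moreover $j$ determines $i$, since the points at two fresh times are more than $\delta$ apart. So the number of repeated times is at most twice the number of times in $[s,N]$ that are not fresh. Its expectation is at most $4\beta(\rho)N$. Since $\EE_{\hat x}\Gamma_2$ is at most the probability that $\tau+s$ is repeated, its average over $\tau$ is at most $C\beta(\rho)$.

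For $\Gamma_3$, partition $\hat X$ into at most $\exp(C\rho^5)$ Borel sets of diameter at most $e^{-\rho^5}$. Let $M_j$ be the conditional law, given $\hat x_0,\dots,\hat x_j$, of the atom that contains $\hat x_N$. Let $\mathcal H_j$ be the expectation of its Shannon entropy. Then $\mathcal H_j$ is non-negative and non-increasing, and $\mathcal H_0\le C\rho^5$. The difference $\mathcal H_\tau-\mathcal H_{\tau+s}$ is the expected relative entropy of $M_{\tau+s}$ with respect to $M_\tau$. By Pinsker's inequality,
\[
\sum_{\tau\in I_\rho}\EE_{\hat x}\|M_{\tau+s}-M_\tau\|_{\ell^1}^2\le2\sum_{\tau\in I_\rho}(\mathcal H_\tau-\mathcal H_{\tau+s})\le Cs\rho^5.
\]
We also have
\[
\|P^{N-\tau-s}_{\hat x_{\tau+s}}-P^{N-\tau}_{\hat x_\tau}\|_\rho\le\|M_{\tau+s}-M_\tau\|_{\ell^1}+2e^{-\rho^5}/\alpha(2\rho).
\]
By the Cauchy--Schwarz inequality, the average of $\EE_{\hat x}\Gamma_3$ is at most $C\sqrt{s/\rho}\le\beta(\rho)$.
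\end{proof}

\subsection{Proof of Theorem~\ref{thm:CP}}
Let $\beta>0$ and $\rho_j=2^j$. The series $\sum_j\beta(\rho_j)$ converges. Choose $j_0$ so that Lemma~\ref{lem:average} applies for $j\ge j_0$ and $C\sum_{j\ge j_0}\beta(\rho_j)\le\beta$. By uniform continuity, there is $\alpha_0>0$ such that two points within $\alpha_0$, driven by the same word, stay within $\alpha(\rho_{j_0})$ until time $2\rho_{j_0}^6$.

Let $\dist(\hat x,\hat y)\le\alpha_0$ and let $N$ be large. Take $j_1\geq j_0$ with $3\rho_{j_1}^6\le N<192\rho_{j_1}^6$, and put $\tau_{j_1+1}=N$. Choose $\tau_j\in I_{\rho_j}$ independently and uniformly for $j_0\le j\le j_1$. Then $\tau_{j+1}\in[3\rho_j^6,192\rho_j^6)$ for each $j$. By Lemma~\ref{lem:average}, the sum
\[
\sum_{j=j_0}^{j_1}\EE_{\hat x}D_{\rho_j}(\hat x_{\tau_j},\tau_{j+1}-\tau_j)
\]
has mean at most $\beta$. Fix times for which it is at most $\beta$.

Drive the two chains by the same word until time $\tau_{j_0}$. If they are within $\alpha(\rho_j)$ at time $\tau_j$, couple their positions at time $\tau_{j+1}$ as in~\eqref{eq:kant}. Otherwise continue independently. Each coordinate has the law of the chain sampled at the times $\tau_j$. The probability that the chains are within $\alpha(\rho_j)$ at time $\tau_j$ but not within $\alpha(\rho_{j+1})$ at time $\tau_{j+1}$ is at most the $j$-th term of the sum. So, with probability at least $1-\beta$, their distance at time $N$ is at most $\exp(-16\rho_{j_1}^4)\le e^{-\sqrt N}$. \qed

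\section{From coupling to physical measures}\label{s:ergodic}

The next proof follows the classical theory of equicontinuous Markov operators~\cite{Ros64,Bre60}; see also~\cite{Mal17}.

\begin{prop}\label{prop:ergodic}
\CP\ implies \fpmp.
\end{prop}

\begin{proof}
Let $\alpha_0$ be given by \CP\ for $\beta=1/2$.

\emph{Stationary measures.} If two minimal closed invariant sets contain points within $\alpha_0$, then by \CP\ they are at distance zero, so they coincide. Hence there are finitely many such sets $K_1,\dots,K_r$. They are pairwise disjoint, and every non-empty closed invariant set contains one of them.

For $\varphi\in C(\hat X)$, \CP\ shows that $(P^n\varphi)_n$ is equicontinuous. By the Arzel\`a--Ascoli theorem and the mean ergodic theorem, its Ces\`aro averages converge uniformly to a $P$-invariant function $\Pi\varphi$. The subset of $K_i$ where $\Pi\varphi|_{K_i}$ is maximal is closed and invariant, so $\Pi\varphi$ is constant on $K_i$. Therefore $K_i$ carries a unique stationary measure $\hat\mu_i$, and its support is $K_i$ by minimality.

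In the same way, a continuous $P$-invariant function attains its maximum and its minimum on $\bigcup K_i$. So it is determined by its values there. Let $u_i$ be the image under $\Pi$ of a continuous function with values in $[0,1]$ that equals $1$ on $K_i$ and $0$ on the other $K_j$. Then $\Pi\varphi=\sum_iu_i\int\varphi\,d\hat\mu_i$. It follows that every stationary measure is a convex combination of the $\hat\mu_i$. This proves 1) of Definition~\ref{def:fpm}.

\emph{Basins.} Start the chain at any $\hat x$. By the law of large numbers for bounded martingale differences, almost surely every limit of its empirical measures is stationary. Each bounded martingale $u_i(\hat x_n)$ converges almost surely, and $u_i$ equals its limit on the support of every limit measure. Since $u_i=\delta_{ij}$ on $K_j$, exactly one of these limits is $1$ and the others are $0$. So the empirical measures converge to the corresponding $\hat\mu_i$, and this happens with probability $u_i(\hat x)$.

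Let $\psi\in C(\Omega\times X)$ depend on $x$ and on the first $l$ letters of $\omega$. Put $\varphi(t,x)=\int\psi(\omega,x)\,d\mathbb P_t(\omega)$. Under $\mathbb P_t$, the variables $\psi(F^n(\omega,x))-\varphi(\hat x_n)$ are bounded martingale differences along each residue class modulo $l$. So their averages tend to zero almost surely. A countable set of such $\psi$ is dense in $C(\Omega\times X)$. Hence, almost surely, $(\omega,x)\in B(\bar\mu_i)$ when the empirical measures of the chain converge to $\hat\mu_i$.

In particular $B(\bar\mu_i)$ has full $\bar\mu_i$-measure, so $\bar\mu_i$ is invariant and ergodic. It is $\mathbb P$-Markovian because $\hat\mu_i$ projects to $p$ and $d\mathbb P_t/d\mathbb P=Q(t,\omega_0)/p(\omega_0)$. The map $(\omega,x)\mapsto(\omega_0,f_{\omega_0}(x))$ sends $\bar\mu_i$ to $\hat\mu_i$, so the $\bar\mu_i$ are distinct. Thus $v_i(x)=\sum_tp(t)u_i(t,x)$, which proves 2).

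\emph{Convergence of the iterates.} We use the Jacobs--de Leeuw--Glicksberg theorem~\cite{dLG61}. For a contraction with relatively compact orbits on a complex Banach space, it says that the space is the direct sum of the closed span of the eigenvectors with unimodular eigenvalues and the space of vectors whose iterates tend to zero. So it suffices to show that the unimodular eigenvalues of $P$ are roots of unity of bounded order.

Let $P\varphi=z\varphi$ with $|z|=1=\max|\varphi|$. By strict convexity of the disc, $K=\{|\varphi|=1\}$ is invariant, and $\varphi=z^N\varphi(\hat x)$ on the support of $P^N_{\hat x}$ for every $\hat x\in K$. By \CP, $\varphi$ takes equal values at points of $K$ within $\alpha_0$. So $\#\varphi(K)$ is at most the number of sets of diameter $\alpha_0$ needed to cover $\hat X$. Since $z\varphi(K)\subset\varphi(K)$, the same number bounds the order of $z$. This proves 3).
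\end{proof}

\section{Finite orbits: Proof of Theorems~\ref{thmA} and~\ref{thmB}}\label{s:final}

Let $U_0\subset\R^q$ be a tubular neighborhood of $\inte X$, with retraction $\pi$.

\subsection{Proof of Theorem~\ref{thmB} and Corollary~\ref{corC}}
Take $U=U_0^k$, $G(\theta,x)=(f^\theta_t(x))_{t\in T}$ and $h_t(\theta,u)=\pi(u_t)$. For $t\ne t'$ the pair $(h_t,h_{t'})$ is a submersion, so this is an unfolding for small $\varepsilon$. Theorem~\ref{thm:CP} and Proposition~\ref{prop:ergodic} give (a).

For (b), project a finite orbit of the perturbed tuple to a set $Y=\{y_1,\dots,y_N\}\subset X$. Let $I$ be the set of pairs $(i,t)$ with $f_t(y_i)\in Y$. Every $i$ occurs in $I$. The orbit meets every state of $T$ by irreducibility, so for a branching noise some $i$ occurs twice, and $\#I\ge N+1$. For a full noise, $\#I=kN$.

Fix $N$, $I$, the indices $j(i,t)$ in the equations $f_t(y_i)=y_{j(i,t)}$, and $\rho$ such that the $y_i$ are more than $e^{-\rho}$ apart. There are countably many choices. A $\delta$-net of $\Theta\times X^N$ has $O(\delta^{-\kappa-dN})$ points. At a net point whose coordinates in $X$ are at least $e^{-\rho}/2$ apart, the equations hold up to $C\delta$ with probability $O(\delta^{d\#I})$, by Lemma~\ref{lem:jets}. So the corresponding set of parameters is covered by a family of $\delta$-balls of expected size $O(\delta^{-\kappa+d(\#I-N)})$. Let $\delta\to0$ and use Fatou's lemma. Almost surely this set has Hausdorff dimension at most $\kappa-d(\#I-N)$, and it is empty if this number is negative. This proves (b). Corollary~\ref{corC} is the case $\kappa=0$. \qed

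\subsection{Proof of Theorem~\ref{thmA}}
Let $f_*$ be the unperturbed map and $f=\pi\circ(f_*+\varepsilon V)$. For each $k\ge2$, let $\theta=(\theta_1,\dots,\theta_k)$ range over tuples of distinct translations. Put $G(\theta,x)=f_*(x)$ and $h_i(\theta,u)=\pi(u)+\theta_i$. On the torus take $U=U_0$. For a domain we have $q=d$ and $\pi=\mathrm{id}$. In that case put $\tau_*=\dist(f_*(X),\partial X)$, let $U$ be the $\tau_*/4$-neighborhood of $f_*(X)$, and require $|\theta_i|<3\tau_*/4$. For small $\varepsilon$ this includes all the translations in the statement.

The transversality condition holds because $h_i$ and $h_j$ never coincide for $i\neq j$. The allowed range of $\varepsilon$ does not depend on $k$ or $\theta$. The parameter sets, for all $k$, are covered by countably many cubes. Applying Theorem~\ref{thm:CP} to each cube, and then Proposition~\ref{prop:ergodic}, proves (a).

For (b), we first show that almost surely no periodic point of $f$ is critical. Fix the period $N$ and a lower bound for the distances between the points of the cycle. A $\delta$-net of $X^N$ has $O(\delta^{-dN})$ points. At a net point that respects half of this bound, consider the $N$ equations of the cycle together with the vanishing of the Jacobian at its first point. By Lemmas~\ref{lem:jets} and~\ref{lem:vol}(i),(iii), they hold up to $C\delta$ with probability $O(\delta^{dN+1/d})$. Letting $\delta\to0$ proves the claim.

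Suppose that (b) fails. By (a) there are finite orbits for arbitrarily small full noises. So there are translations $t_n\ne t'_n$ tending to zero and non-empty finite sets $Y_n\subset X$ that are mapped into themselves by $f+t_n$ and $f+t'_n$. Take $Y_n$ minimal with this property. Then $Y_n$ is generated by any of its points, and
\[
Y_n=(f(Y_n)+t_n)\cup(f(Y_n)+t'_n).
\]
List $Y_n$ in breadth-first order and apply~\eqref{eq:edges} with $k=2$ and a large $\rho$. We get $2\#Y_n\le\#Y_n+2E$, where $E=d(3d+1)$ does not depend on the cube. So $\#Y_n\le2E$.

A subsequence of $Y_n$ converges to a finite set $Y$ with $f(Y)=Y$. The map $f$ permutes $Y$, and by the claim it has no critical point there. So it is injective on a neighborhood of $Y$. For large $n$ this gives $\#f(Y_n)=\#Y_n$, and hence
\[
f(Y_n)+t_n=Y_n=f(Y_n)+t'_n.
\]
Thus $Y_n$ is invariant under the non-zero translation $t_n-t'_n$, which tends to zero. This is incompatible with $\#Y_n\le2E$. \qed

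\end{document}
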